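\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{definition}
\newtheorem{dfn}[para]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Zp}{{\mathbb Z}_p}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bb}{{\bf b}}
\newcommand{\fra}{{\mathfrak a}}
\newcommand{\frb}{{\mathfrak b}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\sB}{{\mathscr B}}
\newcommand{\tiM}{\underline{M}_r}
\newcommand{\tiD}{\underline{D}_r}
\newcommand{\gr}{\operatorname{gr}}
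\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cotimes}{\hat{\otimes}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Depth and cohomology on the building]{Depth of locally analytic representations and cohomology on the Bruhat-Tits building}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of rational points of a connected reductive group over a finite extension of $\Qp$. Patel, Schmidt and Strauch attach a constructible sheaf on the building of $G$ to the dual $M$ of an admissible locally analytic representation. We determine when this sheaf is acyclic with global sections $M$ or, equivalently, when the analytic Schneider-Stuhler complex is a resolution. This happens at large level if and only if $M$ has finite depth, an invariant which we define through characteristic varieties. Finite depth is preserved by subquotients, extensions and parabolic induction. It holds for the representations of Orlik and Strauch and for the locally analytic vectors of the absolutely irreducible admissible unitary Banach representations of $\GL_2(\Qp)$. It can fail in the presence of an infinitesimal character.
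\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\bG$ be a connected reductive group over a finite extension $L$ of $\Qp$, and put $G=\bG(L)$. We write $\frg$ for the Lie algebra of $G$ and $\sB$ for its semisimple Bruhat-Tits building.

\vskip8pt

This paper determines which admissible locally analytic representations of $G$ can be recovered from their localization on $\sB$.

\vskip8pt

We first recall the setting. For a level $e$, Schneider and Stuhler \cite{SS} attach a compact open subgroup $U_x^{(e)}$ to each $x\in\sB$. If a smooth representation is finitely generated and $e$ is large, they resolve it by the chain complex of its $U_x^{(e)}$-invariants. Patel, Schmidt and Strauch \cite{PSS} began to extend this theory to an admissible locally analytic representation $V$, assuming $\bG$ split, $L=\Qp$ and $p>2$. To the coadmissible $D(G)$-module $M=V'_b$ and a radius $r\in[1/p,1)$ they attach a constructible sheaf $\tiM$ with stalks
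$$(\tiM)_x=D_r(U_x^{(e)})\otimes_{D(U_x^{(e)})}M.$$
Tensoring it with a sheaf of twisted operators gives their functor $\mathscr L_{r,\chi}$. Their main result is that this functor is exact for dominant regular $\chi$ and compatible with the constructions of Schneider-Stuhler and Beilinson-Bernstein. They also show that it kills many constituents of principal series. They leave open the problem of finding a homological theory on $\sB$, and sheaves whose global sections are $M$. Such sheaves have since been constructed on formal models of the flag variety \cite{HPSS} and on the rigid flag variety \cite{Ar}.

\vskip8pt

On the building much less is known. The cochain complex of $\tiM$ is dual to the {\it analytic Schneider-Stuhler complex} of $V$, whose terms are sums of spaces of analytic vectors. Lahiri \cite{La} proved that its variant for affinoid analytic vectors resolves the principal series of $\GL_2(L)$. Agrawal and Strauch \cite{AS} defined the complex in general and proved that it resolves a certain compactly induced representation. They asked whether it is a resolution whenever its augmentation is surjective, and they described Ext groups under the hypothesis that it is a resolution. Resolutions of a different shape, also by compactly induced representations, are known for principal series \cite{KS}, \cite{SW} and for bundles on Drinfeld spaces \cite{LSW}.

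\vskip8pt

Our answer uses an analogue of the depth of Moy and Prasad \cite{MP}. For $x\in\sB$ and a large real number $n$, the Moy-Prasad filtration of $\frg$ defines a completed distribution algebra whose graded ring is a polynomial ring. Thus $M$ has a characteristic variety $\Ch_{x,n}(M)$. Let $\cN_{x,n}$ be the union of the annihilators of the $L$-rational minimal parabolic subalgebras; it is a finite union of linear subspaces. The {\it depth} of $M$ is the point beyond which
$$\Ch_{x,n}(M)\subseteq\cN_{x,n}\qquad\text{for all }x\in\sB.$$
It may be infinite. To a level $(e,r)$ we attach a number $n(e,r)$ which tends to infinity with $e$, and also as $r\to1$. We prove (Thm. \ref{thm-main}) that
$$\depth(M)<n(e,r)\ \Longrightarrow\ M\simeq R\Gamma(\sB,\tiM)\ \Longrightarrow\ \depth(M)\leq n(e,r)+1.$$
There is no restriction on $\bG$, $L$ or $p$, and no infinitesimal character is needed. On modules of depth less than $n(e,r)$ the exact functor $M\mapsto\tiM$ is therefore fully faithful, and $\Gamma(\sB,\cdot)$ is a left inverse (Cor. \ref{cor-ff}). Moreover, if $V$ has a finite resolution by compact inductions of any shape, in the sense of Cor. \ref{cor-equiv}, then it has one of Schneider-Stuhler type, and so do all its subquotients.

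\vskip8pt

We then verify the criterion for subquotients of parabolic inductions, including all the representations $\mathcal F^G_P(\cdot,\pi)$ of \cite{OS} with $\pi$ of finite length (Cor. \ref{cor-OS}). We also verify it for the locally analytic vectors of the absolutely irreducible admissible unitary Banach representations of $\GL_2(\Qp)$ (Thm. \ref{thm-GL2}). That the latter are generated by vectors of a fixed radius of analyticity goes back to Colmez and Dospinescu \cite{CD}.

\vskip8pt

One would most like to have a resolution for every admissible representation with infinitesimal character which is generated by its analytic vectors. We show that this is false for every nontrivial semisimple group, if generation is understood topologically (Prop. \ref{prop-counter}). We also answer the question of \cite{AS} in the negative (Prop. \ref{prop-AS}). The second example is generated algebraically, but we do not claim that it is admissible. We do not know an example with both properties.

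\vskip8pt

The proof extends the stalks of $\tiM$ to a sheaf on the space of all valuations of $\frg$. The condition on characteristic varieties gives an excision theorem there, which shows that $R\Gamma(\sB,\tiM)$ does not change as $r\to1$. The converse is proved by microlocalization. The descent to a point of minimal depth is the idea of \cite{MP}, and our use of convexity follows the smooth theory \cite{MS}, \cite{BKV}, \cite{BS}.

\vskip8pt

{\bf Notations.} The prime $p$ is arbitrary, and $K$ is a complete discretely valued extension of $L$ with integers $o_K$ and uniformizer $\varpi$. We regard $G$ as a locally $\Qp$-analytic group and $\frg$ as a $\Qp$-vector space, of dimension $d$. Locally $L$-analytic representations are included as a special case. We write $D(H)=D(H,K)$ and use the theory of coadmissible modules of \cite{ST}. The letter $M$ denotes a coadmissible $D(G)$-module. The letter $B$ denotes a minimal $L$-rational parabolic subgroup, and $\frb$ its Lie algebra.

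\section{Distribution algebras and characteristic varieties}

\subsection{Valuations and lattices}

\begin{para}
A {\it valuation} on $\frg$ is a function $w:\frg\setminus\{0\}\to\bbR$ such that $p^{-w}$ is a non-archimedean norm. Valuations are ordered pointwise. Two of them have a lower bound $\min(w,w')$, a least upper bound $w\vee w'$, and a distance $|w-w'|=\sup_X|w(X)-w'(X)|$. We use the following facts \cite{GI}. Any two valuations have a common orthogonal basis, so every lattice has a $w$-orthogonal basis. Every nonzero vector belongs to a $w$-orthogonal basis. Intervals $[w^-,w^+]$ are compact for the distance.
\end{para}

\begin{para}\label{small}
Fix an algebraic embedding of $G$ in some $\GL_N(\Qp)$. A lattice $\Lambda\subset\frg$ is {\it small} if $[\Lambda,\Lambda]\subseteq p^4\Lambda$ and $\Lambda\subseteq p^2{\rm End}(\mathcal L)$ for some lattice $\mathcal L\subset\Qp^N$. An intersection of two small lattices is small. If $\Lambda$ is small, then $H=\exp\Lambda$ is a uniform open subgroup of $G$, and $\exp$ preserves indices of small sublattices \cite[ch. 4, 9]{DDMS}. The Campbell-Hausdorff formula gives $[H,H]\subseteq\exp(p^4\Lambda)$ and
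$$\log(\exp X\exp Y)\equiv X+Y \bmod p^{j+3}\Lambda\qquad(X,Y\in p^j\Lambda).$$
We put $b_X=\exp(X)-1\in\mathbb Z[H]$.
\end{para}

\begin{para}\label{rho}
Define a decreasing homeomorphism $\rho:\bbR\to(0,1)$ by
$$\rho(t)=p^{-t-1/(p-1)}\quad(t\geq0),\qquad\rho(t)=\rho(t+1)^{1/p}\quad(t\leq0).$$
Then $\rho(t+1)=\max(\rho(t)^p,\rho(t)/p)$. Hence, for $a\in\Zp$, the Gauss norm of $(1+T)^a-1$ at radius $\rho(t)$ is $\rho(t+v_p(a))$. One also has $\rho(t+2)<\rho(t)^2$ for $t<1$.
\end{para}

\subsection{Completed distribution algebras}

\begin{para}
A pair $(\Lambda,w)$ is {\it adapted} if $\Lambda$ is small and the maximum $\overline w$ and the minimum $\underline w$ of $w$ on $\Lambda\setminus p\Lambda$ satisfy $\overline w<1$ and $\overline w-\underline w<2$. Choose a $w$-orthogonal basis $X_1,\dots,X_d$ of $\Lambda$, and put $H=\exp\Lambda$, $b_i=b_{X_i}$ and $\bb^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. Let $A(\Lambda,w)$ be the completion of $D(H)$ for the norm
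$$\Big\|\sum_\alpha d_\alpha\bb^\alpha\Big\|_w=\max_\alpha|d_\alpha|\prod_i\rho(w(X_i))^{\alpha_i}.$$
If $w$ is equal to a constant $t$ on $\Lambda\setminus p\Lambda$, this is the algebra $D_r(H)$ of \cite{ST}, indexed so that $r=\|b_i\|=\rho(t)$.
\end{para}

The following proposition extends results of \cite[\S4]{ST} to several radii. Part (iii) is a Gr\"obner basis argument as in \cite{Ke}, and the proof of (v) is modelled on \cite{AW}.

\begin{prop}\label{prop-A}
Let $(\Lambda,w)$ be adapted, $A=A(\Lambda,w)$ and $\gamma=\rho(\overline w+2)/\rho(\overline w)^2<1$.
\begin{itemize}
\item[(i)] We have $\|b_X\|=\rho(w(X))$ for $X\in\Lambda$, and $\|\bb^\alpha\bb^\beta-\bb^{\alpha+\beta}\|\leq\gamma\|\bb^{\alpha+\beta}\|$. Thus $A$ is a Banach algebra with multiplicative norm, $\|[a,a']\|\leq\gamma\|a\|\|a'\|$, and $\gr A$ is the polynomial ring over $\gr K$ in the symbols $\sigma(b_i)$.
\item[(ii)] An action of $H$ on a Banach space with $\|b_X\|\leq\rho(w(X))$ for all $X\in\Lambda$ extends to a contractive action of $A$. In particular the norm does not depend on the basis, and $A(\Lambda,w)$ is functorial for increasing $\Lambda$ and $w$.
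\item[(iii)] $A$ is left and right noetherian.
\item[(iv)] If $\Lambda'$ has basis $p^{m_i}X_i$ with $m_i\geq0$ and $(\Lambda',w)$ is adapted, then $A(\Lambda',w)\to A$ is isometric and $A=A(\Lambda',w)\otimes_{D(\exp\Lambda')}D(H)$.
\item[(v)] If $(\Lambda,w')$ is adapted, $w\leq w'$ and the $X_i$ are $w'$-orthogonal, then $A(\Lambda,w')$ is left and right flat over $A$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Put $h_i=\exp X_i$. Let $X\in p^j\Lambda\setminus p^{j+1}\Lambda$ and $\exp X=\prod h_i^{a_i}$. By \ref{small}, $X\equiv\sum a_iX_i$ modulo $p^{j+3}\Lambda$. As $\overline w-\underline w<2$, we get $w(X)=\min_i(v_p(a_i)+w(X_i))$. Expanding $\prod(1+b_i)^{a_i}$ and using \ref{rho} gives the first formula.

Give $p$ the weight $1/p$ and $b_i$ the weight $\|b_i\|$. In $\Zp[[H]]$, let $I_c$ be the set of elements of norm at most $c$, and let $I'_c\supseteq I_c$ be the closed span of the words in $p,b_1,\dots,b_d$ of weight at most $c$. We have $b_jb_i-b_ib_j=h_ih_j(h-1)$ with $h\in\exp(p^4\Lambda)$, and
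$$\|h-1\|\leq\rho(\underline w+4)\leq\gamma\|b_i\|\|b_j\|.$$
So exchanging two adjacent letters changes a word of weight $c$ by an element of $I'_{\gamma c}$. Hence $I'_c\subseteq I_c+I'_{\gamma c}$. Since $I_c$ is closed and $I'_c$ tends to $0$ with $c$, iteration gives $I'_c=I_c$. The second formula follows.

(ii) Let a series in the $\bb^\alpha$ act term by term. By continuity this extends the action of the dense subalgebra $K[H]$.

(iii) Order exponents by total degree and then lexicographically. The leading exponent of $a\neq0$ is the largest exponent among its terms of maximal norm. It is additive in products, by (i). Given a left ideal, choose elements $a_1,\dots,a_k$ of it whose leading exponents generate all its leading exponents (Dickson's lemma). Choose $\theta<1$ with $\theta\geq\max(\gamma,|\varpi|)$ such that each term of $a_i$ has norm either $\|a_i\|$ or at most $\theta\|a_i\|$.

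Let $a$ lie in the ideal. Cancel its leading term by some $c\bb^\beta a_i$, and repeat. If the current norm is $\nu$, a step only creates terms of norm $\nu$ with smaller exponent and terms of norm at most $\theta\nu$. Only finitely many terms of $a$ have norm greater than $\theta\|a\|$. So after finitely many steps the norm is at most $\theta\|a\|$. Iterating, we find $a\in\sum Aa_i$. Right ideals are treated in the same way.

(iv) The element $b'_i=(1+b_i)^{p^{m_i}}-1$ is a monic polynomial in $b_i$. Its top term has maximal norm, because $w(p^{m_i}X_i)<1$. By division in one variable, the products $\prod_i(b_i')^{\beta_i}b_i^{\alpha_i}$ with $0\leq\alpha_i<p^{m_i}$ form an orthogonal basis of $A$. By (i) so do the products $(\bb')^\beta\bb^\alpha$. Thus these $\bb^\alpha$, and hence also the corresponding $\prod h_i^{\alpha_i}$, form a basis of $A$ over $A(\Lambda',w)$. The latter lie in distinct cosets of $\exp\Lambda'$, and their number is its index.

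(v) The segment from $w$ to $w'$ consists of adapted valuations. By subdividing it we may assume that $w$ and $w'$ differ on only one basis vector, say $X_1$, and that $b=b_1$ satisfies $r':=\|b\|_{w'}\geq\gamma\|b\|_w$. For a Banach module $N$ let $N\{T\}$ be the space of series $\sum T^in_i$ with $\|n_i\|(r')^i\to0$. Division in the variable $b$ gives an exact sequence of right $A$-modules
$$0\lra A\{T\}\xrightarrow{\ T-b\ }A\{T\}\lra A(\Lambda,w')\lra0.$$
By (iii) and \cite[Prop. 2.1]{ST}, finitely generated $A$-modules are Banach modules and their homomorphisms are strict. So $A\{T\}\otimes_AN=N\{T\}$ for such $N$, and $A\{T\}$ is flat. It remains to see that $T-b$ is injective on $N\{T\}$.

An element of the kernel satisfies $bn_0=0$ and $bn_{i+1}=n_i$. The submodule generated by all $n_i$ is generated by some $n_0,\dots,n_k$, and these are killed by $b^{k+1}$. From $b^ia=\sum_l\binom il({\rm ad}\,b)^{i-l}(a)b^l$ we see that $b^i$ has norm $O((\gamma\|b\|_w)^i)$ on this submodule. Thus $\|n_j\|=\|b^in_{j+i}\|=O((r')^i\|n_{j+i}\|)$, which tends to $0$. The other side is symmetric.
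\end{proof}

\begin{para}\label{Mw}
We call $w$ {\it good} if $\Lambda_w=\{X:w(X)>-1\}$ is small. Then $(\Lambda_w,w)$ is adapted, and we put
$$H_w=\exp\Lambda_w,\qquad A_w=A(\Lambda_w,w),\qquad M_w=A_w\otimes_{D(H_w)}M.$$
For $w\leq w'$ there is a natural map $M_w\to M_{w'}$. If $(\Lambda,w)$ is any adapted pair, two applications of (iv), to $\Lambda\cap\Lambda_w$, give
$$M_w=A(\Lambda,w)\otimes_{D(\exp\Lambda)}M.$$
By (v), $A_w$ is flat over $D_s(H_w)$ for $s$ close to $1$. It is therefore flat over $D(H_w)$ and over $\Zp[[H_w]]$ \cite[Rem. 3.2, Prop. 4.7]{ST}. So $M\mapsto M_w$ is exact, and $M_w$ is finitely generated over $A_w$.
\end{para}

\subsection{Characteristic varieties}

Let $A=A(\Lambda,w)$, and let $N$ be a finitely generated $A$-module. We give it the quotient norm defined by a column $\xi=(\xi_i)$ of generators.

\begin{lemma}\label{lem-sub}
For $0\neq f\in A$ the following are equivalent.
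\begin{itemize}
\item[(a)] The spectral radius of $f$ on $N$ is less than $\|f\|$.
\item[(b)] $f^k\xi=E\xi$ for some $k\geq1$ and some matrix $E$ over $A$ with $\|E\|<\|f\|^k$.
\item[(c)] $\sigma(f)$ is nilpotent on $\gr N$.
\end{itemize}
\end{lemma}

\begin{proof}
Each of (a) and (c) gives $\|f^k\xi_i\|<\|f\|^k$ for large $k$, hence (b). If (b) holds, the identity $f^ka\xi_i=af^k\xi_i+[f^k,a]\xi_i$ bounds the operator norm of $f^k$ by $\max(\|E\|,\gamma\|f\|^k)$. This gives (a) and (c).
\end{proof}

\begin{para}\label{Ch}
In this situation we say that $f$ is {\it subdominant} on $N$. The symbols of the subdominant elements span a homogeneous radical ideal of $\gr A$. Its zero set is the {\it characteristic variety} $\Ch(N)$. A short exact sequence of Banach spaces over $K$ splits, so (a) shows that $\Ch(N)=\Ch(N')\cup\Ch(N/N')$ for every submodule $N'$.

For good $w$ we put $\Ch_w(M)=\Ch(M_w)\subseteq{\rm Spec}(\gr A_w)$. We call $X$ {\it $w$-primitive} if $-1<w(X)\leq0$. The map $X\mapsto\sigma(b_X)$ on such vectors identifies $\gr A_w$ with $\gr K\otimes_{\bbF_p}{\rm Sym}(\gr_w\frg)$, where
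$$\gr_w\frg=\bigoplus_{-1<t\leq0}\{w\geq t\}/\{w>t\}$$
has dimension $d$ over $\bbF_p$. For a subspace $\mathfrak h\subseteq\frg$, let $\fra_w(\mathfrak h)$ be the ideal generated by the $\sigma(b_X)$ with $X\in\mathfrak h$ and $X$ $w$-primitive. There are only finitely many such ideals.
\end{para}

\begin{lemma}\label{lem-shift}
Let $A_1$ be either $A$, or a subalgebra $D_s(H)$ as in Prop. \ref{prop-A} (v). Let $N$ be a finitely generated $A_1$-module, and let $f\in A_1$ be subdominant on $A\otimes_{A_1}N$. There are square matrices $\Theta_j=f^{k_j}-E_j$ over $A_1$, for $j\geq0$, with $\|E_j\|_w<\|f\|_w^{k_j}$ and with the following property. If $T$ is a complex of right $A_1$-modules in degrees $[0,l]$ on which $\Theta_0,\dots,\Theta_j$ act as quasi-isomorphisms, then $T\otimes^{\mathbb L}_{A_1}N$ has no cohomology in degrees $\geq l-j$. The same holds with left and right exchanged.
\end{lemma}

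\begin{proof}
The relations among generators of $N$ are dense in the relations among the same generators of $A\otimes N$. So (b) gives a matrix $\Theta_0$ of the required form whose rows are relations in $N$. It is injective, because the norm is multiplicative. Its cokernel $P_0$ surjects onto $N$, with kernel $N_1$ say. By (b), $f$ is subdominant on $A\otimes P_0$, hence by flatness on $A\otimes N_1$. Continue with $N_1$ to get $\Theta_1$, $P_1$, $N_2$, and so on. The hypothesis on $T$ says that $T\otimes^{\mathbb L}P_i=0$ for $i\leq j$. Therefore $T\otimes^{\mathbb L}N\simeq T\otimes^{\mathbb L}N_{j+1}[j+1]$.
\end{proof}

\section{A sheaf on the space of valuations}

\subsection{Exact cubes}

\begin{prop}\label{prop-cube}
Let $w_0$ be good, let $X_1,\dots,X_l$ be $w_0$-primitive, and suppose that $f=b_{X_1}\cdots b_{X_l}$ is subdominant on $M_{w_0}$. The following holds for all sufficiently small $\epsilon>0$. Put $t_i=w_0(X_i)+\epsilon$ and let $|w-w_0|\leq\epsilon$. For $S\subseteq\{1,\dots,l\}$ let $w_S$ be the least valuation $\geq w$ with $w_S(X_i)\geq t_i$ for $i\in S$. If all $w_S$ are good, the total complex of the cube $S\mapsto M_{w_S}$ is exact.
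\end{prop}

\begin{proof}
Put $\Lambda=\Lambda_{w_0}$, and fix $A_1=D_s(H_{w_0})$ with $s$ close to $1$. Apply Lem. \ref{lem-shift} to $N=A_1\otimes_{D(H_{w_0})}M$. The norm $\|E_j\|_{w_0-\epsilon}$ is continuous in $\epsilon$. So for small $\epsilon$ we have
\begin{equation}\label{eq-eps}
\|E_j\|_{w_0-\epsilon}<\prod_i\rho(t_i)^{k_j}\qquad(0\leq j\leq l).
\end{equation}
We also take $2\epsilon$ less than the least gap between two values of $w_0$. Note that $w_0-\epsilon\leq w_S\leq w_0+\epsilon$. Hence $(\Lambda,w_S)$ is adapted. Moreover, a $w_S$-orthogonal basis is $w_0$-orthogonal up to an error of $2\epsilon$, hence exactly so, and it can be rescaled to a basis of $\Lambda$.

Let $(T,\partial)$ be the total complex of $S\mapsto A(\Lambda,w_S)$, with the maximum norm. It consists of flat right $A_1$-modules, and $T\otimes_{A_1}N$ is the complex in the statement. By Lem. \ref{lem-shift} it is enough to show that $\Theta_0,\dots,\Theta_l$ act on $T$ as quasi-isomorphisms.

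Let $u_i$ be right multiplication by $b=b_{X_i}$ on $T$. For $i\notin S$, choose a $w_S$-orthogonal basis of $\Lambda$ whose last vector is $X_i$. It is orthogonal for $w_{S\cup\{i\}}$ too, and the two valuations agree on its other vectors. Therefore
$$A(\Lambda,w_S)/A(\Lambda,w_S)b\lra A(\Lambda,w_{S\cup\{i\}})/A(\Lambda,w_{S\cup\{i\}})b$$
is an isometric isomorphism. So $T/Tb$ has a contracting homotopy of norm at most $1$. Lift it by isometric linear sections to an operator $h$ on $T$ which vanishes on $Tb$. The chain map $1-\partial h-h\partial$ has image in $Tb$, so it equals $u_i\tau_i$ for a unique chain map $\tau_i$. Since $\|b\|_{w_S}\geq\rho(t_i)$ for all $S$, we have $\|\tau_i\|\leq\rho(t_i)^{-1}$. Since $hu_i=0$, we have $\tau_iu_i=1$. Thus $\tau_i$ is a homotopy equivalence.

By composing we obtain a homotopy equivalence $\tau$ which is a left inverse of multiplication by $f^{k_j}$, with $\|\tau\|\leq\prod_i\rho(t_i)^{-k_j}$. Then $\tau\Theta_j=1-\tau E_j$ is an automorphism, by (\ref{eq-eps}). Hence $\Theta_j$ is a quasi-isomorphism.
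\end{proof}

\subsection{Excision}

\begin{para}
We give the set of good valuations the {\it order topology}, whose open sets are the upward closed sets. A sheaf on it is a functor on this ordered set. In particular $w\mapsto M_w$ is a sheaf $\cM$.

Let $\cP=[w^-,w^+]$ be an interval of good valuations, and put $\cP_w=[w,w^+]$. The constant sheaf $K_{\cP_w}$ on $\cP_w$, extended by zero, is projective and represents the stalk at $w$. In particular $R\Gamma(\cP,\cM)=M_{w^-}$. We call $w_0\in\cP$ {\it removable} if there are $w_0$-primitive vectors $X_1,\dots,X_l$ with $w_0(X_i)<w^+(X_i)$ such that $b_{X_1}\cdots b_{X_l}$ is subdominant on $M_{w_0}$.
\end{para}

\begin{prop}\label{prop-excision}
Let $\cU\subseteq\cP$ be open. Suppose that every point in the metric closure of $\cP\setminus\cU$ is removable. Then $M_{w^-}\to R\Gamma(\cU,\cM)$ is an isomorphism.
\end{prop}

\begin{proof}
Call $Y\subseteq\cP$ negligible if $\Ext^*(\mathcal K,\cM)=0$ for every sheaf $\mathcal K$ on $\cP$ whose stalks vanish outside $Y$. We must show that $\cP\setminus\cU$ is negligible. A finite union of locally closed negligible sets $Y_i$ is negligible, since a sheaf with stalks in the union has a finite filtration in which each quotient has its stalks in one $Y_i$. By compactness, it suffices to find for each removable $w_0$ a locally closed negligible set which is a metric neighbourhood of $w_0$.

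Represent each nonzero homogeneous element of $\gr_{w_0}\frg$ by a $w_0$-primitive vector $X$. Add to the list $X_1,\dots,X_l$ those representatives with $w_0(X)<w^+(X)$. The product remains subdominant. Take $\epsilon$ as in the proof of Prop. \ref{prop-cube}, and so small that $t_i\leq w^+(X_i)$ for all $i$. Put
$$Y=\{w\in\cP:\ w\geq w_0-\epsilon,\ \ w(X_i)<t_i\text{ for all }i\}.$$
This is a locally closed set and a metric neighbourhood of $w_0$.

Let $w\in Y$. Every representative $X$, in the list or not, satisfies $w(X)<w_0(X)+\epsilon$. Any $w_0$-primitive vector has the form $X+X'$ with $w_0(X')>w_0(X)+2\epsilon$, so that $w(X+X')=w(X)$. Hence $|w-w_0|\leq\epsilon$. The valuations $w_S$ lie in $\cP$, and the cube of projective sheaves $K_{\cP_{w_S}}$ resolves $K_{Y\cap\cP_w}$, as one sees on stalks. By Prop. \ref{prop-cube}, $\Ext^*(K_{Y\cap\cP_w},\cM)=0$.

Every sheaf with stalks in $Y$ is a quotient of a direct sum of sheaves $K_{Y\cap\cP_w}$ with $w\in Y$, and the kernel again has its stalks in $Y$. Dimension shifting shows that $Y$ is negligible.
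\end{proof}

\begin{lemma}\label{lem-pull}
Let $Z$ be a compact Hausdorff space and $\phi:Z\to\cP$ a continuous map with finite image. Suppose that each $Z_w=\{z:\phi(z)\leq w\}$ is empty or contractible, and put $\cU=\{w:Z_w\neq\emptyset\}$. Then $R\Gamma(\cU,\cM)\simeq R\Gamma(Z,\phi^{-1}\cM)$.
\end{lemma}

\begin{proof}
By the Godement resolution we may replace $\cM$ by a flabby sheaf with stalks $\prod_{w\geq\mu}E_w$ at $\mu$, for some vector spaces $E_w$. Its sections over $\cU$ are $\prod_{w\in\cU}E_w$. There are only finitely many distinct closed sets $Z_w$, and the inverse image is a finite sum of constant sheaves on them. Its cohomology is $\prod_{w\in\cU}E_w$ in degree $0$.
\end{proof}

\section{Depth and sheaves on the building}

\subsection{Moy-Prasad valuations}

\begin{para}
Let $\frg_{x,n}$ be the Moy-Prasad filtration at $x\in\sB$ (\cite{MP}, \cite[ch. 13]{KP}), normalized by $p\frg_{x,n}=\frg_{x,n+1}$. Put
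$$w_x(X)=\sup\{n:X\in\frg_{x,n}\},\qquad w_{x,n}=w_x-n.$$
The family $w_x$ is $G$-equivariant. Consider an apartment, with relative root system $\Phi$. For $x,y$ in it, the decomposition $\frg=\bigoplus_{\alpha\in\Phi\cup\{0\}}\frg_\alpha$ is $w_x$-orthogonal, and
$$w_y=w_x+\alpha(y-x)\quad\text{on }\frg_\alpha.$$
The restriction of $w_x$ to a Levi subalgebra containing $\frg_0$ is a Moy-Prasad valuation of that subalgebra. Any two points lie in a common apartment. Given $x$ and $B$, some apartment through $x$ has its torus in $B$. We use the proper metric $\delta(x,y)=|w_x-w_y|=\max_\alpha\alpha(y-x)$.

For a valuation $\mu$, let $m_\mu(y)$ be the least $m$ with $w_{y,m}\leq\mu$. On an apartment it has the form
$$m_\mu(y)=\max_{\alpha\in\Phi\cup\{0\}}(\alpha(y)+c_\alpha),$$
where the term indexed by $\alpha$ is the maximum of $w_y-\mu$ on $\frg_\alpha$. So $m_\mu$ is convex. In particular the balls for $\delta$ are convex. Since $m_\mu(y)-\delta(x,y)$ is bounded in $y$, the function $m_\mu$ attains a minimum $m(\mu)$. Clearly $|m(\mu)-m(\mu')|\leq|\mu-\mu'|$.
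\end{para}

\begin{lemma}\label{lem-min}
There is a constant $c_0$, depending only on $G$, such that the following holds for every valuation $\mu$.
\begin{itemize}
\item[(i)] If $m(\mu)\leq m\leq m_\mu(x)$, there is $y$ with $m_\mu(y)\leq m$ and $\delta(x,y)\leq c_0(m_\mu(x)-m)$.
\item[(ii)] If $m_\mu(y)=m(\mu)=m$, then every $\frb$ contains a vector $X\neq0$ with $\mu(X)=w_{y,m}(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Work in an apartment containing $x$ and a minimum point. The system of inequalities $\alpha(y)+c_\alpha\leq m$ has a solution, and $x$ violates it by at most $m_\mu(x)-m$. By Hoffman's theorem \cite{Ho}, the distance from $x$ to the set of solutions is at most this amount times a constant which depends only on the linear forms $\alpha$.

(ii) Take an apartment through $y$ with torus in $B$. If the assertion fails, then $\alpha(y)+c_\alpha<m$ for $\alpha=0$ and for the roots of $B$. Move $y$ slightly in a direction on which the roots of $B$ are positive. This decreases the remaining terms, hence decreases $m_\mu$, a contradiction.
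\end{proof}

\subsection{Depth}

\begin{para}
We fix $n_0$ so large that, for all $x$ and all $n\geq n_0$, every valuation $w$ within distance $2c_0+3$ of $w_{x,n}$ is good and $H_w$ fixes a neighbourhood of $x$. This is possible because $G$ acts cocompactly on $\sB$. We abbreviate the index $w_{x,n}$ to $x,n$, and we put
$$\cN_{x,n}=\bigcup_BV(\fra_{x,n}(\frb))\subseteq{\rm Spec}(\gr A_{x,n}).$$
\end{para}

\begin{dfn}
The {\it depth} of $M$ is the infimum in $[n_0,\infty]$ of the numbers $n\geq n_0$ such that $\Ch_{x,m}(M)\subseteq\cN_{x,m}$ for all $x\in\sB$ and all $m>n$. The depth of an admissible representation is that of its dual.
\end{dfn}

\begin{para}\label{test}
Choose finitely many $B$ which give all the ideals $\fra_{x,m}(\frb)$. Then $\Ch_{x,m}(M)\subseteq\cN_{x,m}$ if and only if every product $\prod_Bb_{X_B}$, with $X_B\in\frb$ primitive for $w_{x,m}$, is subdominant on $M_{x,m}$. By \ref{Mw} and \ref{Ch},
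\begin{equation}\label{eq-serre}
\depth(M)=\max(\depth(M'),\depth(M/M'))
\end{equation}
for every closed submodule $M'$.
\end{para}

\subsection{The constructible sheaves}

\begin{para}\label{sheaf}
A {\it level} is a pair $(e,r)$ of real numbers with $e\geq n_0+1$ and $1/p\leq r<1$. Put
$$U_x^{(e)}=\exp\frg_{x,e+},\qquad t=\rho^{-1}(r)<1,\qquad n=n(e,r)=e-t.$$
For split $\bG$ and $e\in v_p(L^\times)$ these are the groups of \cite{SS} and \cite{PSS}, as their root space decomposition shows. Let $\lambda_x$ be the valuation which equals $t$ on $\frg_{x,e+}\setminus p\frg_{x,e+}$. Then $\lambda_x=\lceil w_x-e\rceil-1+t$, whence
\begin{equation}\label{eq-lambda}
w_{x,n+1}\leq\lambda_x<w_{x,n}.
\end{equation}
The map $\lambda:x\mapsto\lambda_x$ is continuous for the order topology, and it has finite image on compact sets. We define
$$\tiM=\lambda^{-1}\cM.$$
By \ref{Mw} its stalk at $x$ is $D_r(U_x^{(e)})\otimes_{D(U_x^{(e)})}M$. So it is the sheaf of \cite{PSS}, a $G$-equivariant module over the sheaf $\tiD$ with stalks $D_r(U_x^{(e)})$.

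For any valuation $\mu$, the set $\{x:\lambda_x\leq\mu\}$ is closed and convex. Indeed, it is defined by $\frg_{x,e+}\subseteq\{\mu\geq t\}$, and in an apartment this is one closed condition $\alpha(x)\leq{\rm const}$ for each $\frg_\alpha$.
\end{para}

\begin{para}\label{complex}
We subdivide the facets of $\sB$ so that $\frg_{x,e}$ and $\frg_{x,e+}$ are constant on them. No subdivision is needed for the groups of \cite{PSS}. Write $M_F$ for the stalk of $\tiM$ on a facet $F$. Then $R\Gamma(\sB,\tiM)$ is computed by the oriented cochain complex with terms $C^q=\prod_{\dim F=q}M_F$.

If $M=V'_b$, then $V_F=(M_F)'$ is the subspace of $D_r(U_F^{(e)})$-analytic vectors of $V$. The continuous dual of $0\to M\to C^\bullet$ is the augmented analytic Schneider-Stuhler complex
$$\cdots\lra\bigoplus_{\dim F=1}V_F\lra\bigoplus_{\dim F=0}V_F\lra V\lra0.$$
For split $\bG$ this is the complex of \cite{AS}. By the Hahn-Banach and closed range theorems for Fr\'echet spaces, it is exact if and only if $M\simeq R\Gamma(\sB,\tiM)$.
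\end{para}

\section{From sheaves back to representations}

\subsection{The cohomology of the sheaves}

\begin{thm}\label{thm-main}
Let $(e,r)$ be a level and $n=n(e,r)$.
\begin{itemize}
\item[(i)] If $\depth(M)<n$, then $M\to H^0(\sB,\tiM)$ is bijective and $H^q(\sB,\tiM)=0$ for $q>0$.
\item[(ii)] If the conclusion of (i) holds, then $\depth(M)\leq n+1$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of (i)]
Put $r'=\rho(t-1)$. The sheaf $\underline M_{r'}$ belongs to the valuations $\lambda_x-1$. We first show that
\begin{equation}\label{eq-step}
R\Gamma(\sB,\underline M_{r'})\lra R\Gamma(\sB,\tiM)
\end{equation}
is an isomorphism. Let $\Delta=\{(x,y)\in\sB\times\sB:\delta(x,y)\leq2c_0\}$, with projections $p_1,p_2$. Let $\mathcal E$ be the inverse image of $\cM$ under $(x,y)\mapsto(\lambda_x-1)\vee\lambda_y$. There are natural maps
$$\underline M_{r'}\lra Rp_{1*}\mathcal E,\qquad\tiM\lra Rp_{2*}\mathcal E.$$
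The restriction of $\mathcal E$ to the diagonal is $\tiM$. On cohomology, composing with this restriction turns the first map into (\ref{eq-step}) and the second into the identity. So it suffices to prove that both maps are isomorphisms. The $p_i$ are proper, with convex balls as fibres. We may therefore compute stalks on the fibres, where Lem. \ref{lem-pull} applies by the convexity in \ref{sheaf}.

For $p_2$, fix $y$ and take $\cP=[\lambda_y,\lambda_y+2c_0]$. The point $x=y$ of the fibre maps to $\lambda_y$. Hence $\cU=\cP$, and the stalk is $M_{\lambda_y}$, as required.

For $p_1$, fix $x$ and take $w^-=\lambda_x-1$ and $w^+=w^-+2c_0+3$. By (\ref{eq-lambda}),
\begin{equation}\label{eq-window}
w_{x,n+2}\leq w^-,\qquad\lambda_y<w_{y,n}<w^+\quad\text{if }\delta(x,y)\leq2c_0.
\end{equation}
The stalk is $R\Gamma(\cU,\cM)$, where $\cU$ consists of the $\mu\in\cP$ with $\mu\geq\lambda_y$ for some such $y$. By Prop. \ref{prop-excision} we must show that the points of the metric closure of $\cP\setminus\cU$ are removable.

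Every $\mu\in\cP$ has $m_\mu(x)\leq n+2$. If $m(\mu)\leq n$, then Lem. \ref{lem-min} (i) gives $y$ with $\delta(x,y)\leq2c_0$ and $\mu\geq w_{y,n}>\lambda_y$, so $\mu\in\cU$. Hence a point $\mu$ of the closure has $m:=m(\mu)\geq n$. By the same lemma the minimum is attained at some $y$ with $\delta(x,y)\leq2c_0$. Put $w=w_{y,m}$. Then $w\leq\mu$, and $w<w^+$ by (\ref{eq-window}).

For each $B$ in a finite set as in \ref{test}, Lem. \ref{lem-min} (ii) gives $X_B\in\frb$ with $\mu(X_B)=w(X_B)\in(-1,0]$. Since $m>\depth(M)$, the product $f=\prod b_{X_B}$ is subdominant on $M_w$. The map $A_w\to A_\mu$ is contractive and preserves $\|f\|$, and the image of $M_w$ generates $M_\mu$. By Lem. \ref{lem-sub} (b), $f$ is subdominant on $M_\mu$. As $\mu(X_B)<w^+(X_B)$, the point $\mu$ is removable. This proves that (\ref{eq-step}) is an isomorphism.

The same argument applies to all the radii $r_j=\rho(t-j)$, which tend to $1$. For each facet, the stalks at these radii have projective limit $M$ and vanishing $\varprojlim^1$ \cite[\S3, Thm. B]{ST}. So the cochain complexes have vanishing $\varprojlim^1$, and their limit is the cochain complex of $\sB$ with constant coefficients $M$. Their transition maps are quasi-isomorphisms. Hence each of them has the cohomology of the limit, which is $M$ in degree $0$ because $\sB$ is contractible.
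\end{proof}

\subsection{Microlocalization}

Part (ii) of the theorem is the case $n_1=n+1$ of the next proposition. Indeed, by (\ref{eq-lambda}), $M_F$ is a module over $A_{y,n+1}$ for $y\in F$.

\begin{prop}\label{prop-conv}
Let $n_1\geq n_0$, and let $0\to M\to C^0\to\cdots\to C^q\to0$ be an exact sequence of continuous $G$-maps. Suppose that each $C^j$ is a countable product of Banach spaces $W_i$ which are permuted by $G$. Suppose also that for each $i$ there is $y\in\sB$ such that $H_{y,n_1}$ stabilizes $W_i$ and acts on it through a contractive action of $A_{y,n_1}$. Then $\depth(M)\leq n_1$.
\end{prop}

\begin{proof}
Let $w=w_{x,m}$ with $m>n_1$, and put $H=H_w$ and $A=A_w$. Let $f=\prod b_{X_B}$ be as in \ref{test}. We must show that $f$ is subdominant on $M_w$.

{\it Step 1.} We microlocalize at $f$, as in Schneider's appendix to \cite{Za}. The multiplicative norm of the noetherian domain $A$ extends to its skew field of fractions. Let $Q$ be the closure of $\bigcup_kf^{-k}A$ in the completion of this skew field. The convergent series $af^{-1}=\sum_{j\geq0}f^{-j-1}({\rm ad}f)^j(a)$ shows that $Q$ is a Banach algebra. If $\sigma(b_X)=\sigma(b_{X_B})$ for some $B$, then $b_X$ divides an element with the same symbol as $f$, and so $b_X$ is a unit in $Q$.

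For a Fr\'echet space $C$ with a continuous $H$-action, let $H$ act on $Q\cotimes_KC$ by $h(a\otimes c)=ah^{-1}\otimes hc$. This extends to an action of $\Zp[[H]]$. Put
$$\Psi_j(C)=\Tor_j^{\Zp[[H]]}(\Zp,Q\cotimes_KC).$$
As a Banach space $Q$ is isomorphic to a space $c_0(I)$, so $Q\cotimes_K-$ is exact and commutes with countable products. Since $\Zp[[H]]$ is noetherian, the $\Psi_j$ also commute with countable products.

{\it Step 2.} We claim that $\Psi_*(C^j)=0$. Decompose the index set into $H$-orbits. By Shapiro's lemma and the transfer, it suffices to show for each $i$ that
$$\Tor_*^{\Zp[[H']]}(\Zp,W)=0,\qquad W=Q\cotimes_KW_i,$$
for one open subgroup $H'\subseteq H$ stabilizing $W_i$. Let $y$ be as in the hypothesis. Put $w'=w_{y,n_1}$, $\mu=\min(w,w')$ and $H'=H_\mu$. For $X\in\Lambda_\mu$ and $h=\exp X$, the element $b_X$ acts on $W$ as
\begin{equation}\label{eq-two}
(h^{-1}-1)\otimes h+1\otimes(h-1),
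\end{equation}
where $h^{-1}-1$ multiplies $Q$ on the right. The two summands have norms at most $\rho(w(X))$ and $\rho(w'(X))$. By Prop. \ref{prop-A} (ii), $W$ is a contractive $A_\mu$-module. By flatness the groups in question are $\Tor_*^{A_\mu}(K,W)$.

Take an apartment containing $x$ and $y$, and a minimal parabolic subgroup $B'$ containing its torus whose roots are nonnegative on $y-x$. Then $w'>w$ on $\frb'$. Let $B$ be the member of our finite set with $\fra_w(\frb)=\fra_w(\frb')$. Choose a $w$-primitive $X\in\frb'$ with $\sigma(b_X)=\sigma(b_{X_B})$. Then $\mu(X)=w(X)$. The first summand in (\ref{eq-two}) has an inverse of norm $\rho(\mu(X))^{-1}$, and the second has norm less than $\rho(\mu(X))$. So $b_X$ has an inverse on $W$ of norm $\|b_X\|_\mu^{-1}$.

It follows that every matrix $b_X^k-E$ over $A_\mu$ with $\|E\|_\mu<\|b_X\|_\mu^k$ acts invertibly on the corresponding power of $W$. The element $b_X$ is subdominant on the trivial right module $K$. Lem. \ref{lem-shift} now gives $\Tor_*^{A_\mu}(K,W)=0$, which proves the claim.

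{\it Step 3.} By Step 2 and the given finite resolution, $\Psi_0(M)=0$. Write $M_w=A^a/\mathcal R$. The natural map $Q\cotimes_KM\to Q^a/\overline{Q\mathcal R}$ is continuous and $H$-invariant, and it has dense image. It factors through $\Psi_0(M)$, so $Q\mathcal R$ is dense in $Q^a$. Thus, for large $k$, each standard basis vector is at distance less than $1$ from an element of $f^{-k}\mathcal R$. Multiplying by $f^k$ gives condition (b) of Lem. \ref{lem-sub}.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{cor-equiv}
For an admissible representation $V$ with dual $M$, the following are equivalent.
\begin{itemize}
\item[(a)] $V$ has finite depth.
\item[(b)] The analytic Schneider-Stuhler complex resolves $V$ whenever $n(e,r)$ is large enough.
\item[(c)] It resolves $V$ at some level.
\item[(d)] There is a finite exact sequence $0\to M\to C^0\to\cdots\to C^q\to0$ of continuous $G$-maps in which each $C^j$ is a finite product of representations $\Ind_J^GW=\prod_{g\in G/J}gW$. Here $J$ is open, $W$ is a Banach space, and $J$ acts on $W$ continuously for the operator norm.
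\end{itemize}
These conditions pass to closed subrepresentations, quotients and extensions.
\end{cor}

\begin{proof}
Thm. \ref{thm-main} and \ref{complex} give (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d). Assume (d) and fix $y\in\sB$. For large $n_1$, all $b_X$ with $X\in\Lambda_{y,n_1}$ have norm at most $\rho(0)$ on each of the finitely many $W$. By \ref{rho} they then have norm at most $\rho(w_{y,n_1}(X))$. So Prop. \ref{prop-A} (ii) and Prop. \ref{prop-conv} give (a). The last assertion is (\ref{eq-serre}).
\end{proof}

\begin{cor}\label{cor-ff}
The functor $M\mapsto\tiM$, from coadmissible modules of depth less than $n(e,r)$ to $G$-equivariant $\tiD$-modules, is exact and fully faithful. It has $\Gamma(\sB,\cdot)$ as a left inverse.
\end{cor}

\begin{proof}
Only fullness remains to be shown. A morphism $\tiM\to\underline M'_r$ is continuous on stalks, since these are finitely generated Banach modules. By the open mapping theorem, $M$ and $M'$ are closed subspaces of their modules of $0$-cochains. So the induced $G$-map $M\to M'$ is continuous, hence $D(G)$-linear. It induces the given morphism, because $M$ generates the stalks.
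\end{proof}

\begin{cor}\label{cor-dim}
Let $M$ have finite depth, let $x$ be a vertex of $\sB$, and put $D_r=D_r(U_x^{(e)})$. Then $\Ext^i_{D_r}((\tiM)_x,D_r)=0$ for $i<\dim\frb$ and every level. In other words, the dimension of $M$ in the sense of \cite[\S8]{ST} is at most $\dim_{\Qp}G/B$.
\end{cor}

\begin{proof}
Take $w=w_{x,m}$ for a large integer $m$, and $A=A(\frg_{x,e+},w)$. The regular ring $\gr A$ is finite over $\gr A_w$, by the proof of Prop. \ref{prop-A} (iv). So the characteristic variety of $M_w$ over $A$ has codimension at least $\dim\frb$. Therefore $\Ext^i_{\gr A}(\gr M_w,\gr A)=0$ for $i<\dim\frb$. Since $w$ has rational values, the filtration of $A$ is discrete and complete, and it follows that $\Ext^i_A(M_w,A)=0$ for these $i$. Finally, $D_r$ is flat over $A$ by Prop. \ref{prop-A} (v).
\end{proof}

\section{Examples}

\subsection{Parabolic induction}

Let $P$ be a parabolic subgroup with Levi quotient $G_1$. The locally analytic induction of an admissible representation of $G_1$ is admissible \cite[\S2.1]{Em}.

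\begin{prop}\label{prop-ind}
If $V_1$ is an admissible representation of $G_1$, then $\depth(\Ind_P^GV_1)\leq\max(n_0,\depth V_1)$.
\end{prop}

\begin{proof}
Let $N$ and $M$ be the duals of $V_1$ and $\Ind_P^GV_1$. Let $w=w_{x,m}$, with $m$ greater than the stated bound. Evaluation at $g\in G$ has a transpose $\iota_g:N\to M$, which is equivariant for a conjugate $P_g$ of $P$. Let $g$ run through the finitely many $(P,H_w)$-double cosets. By Hahn-Banach the images of the $\iota_g$ generate a dense $D(H_w)$-submodule of $M$. Hence they generate $M_w$, and it suffices to treat the submodule $M_g\subseteq M_w$ generated by one image.

Choose an apartment through $x$ with torus in $P_g$. Let ${\rm Lie}(P_g)=\frg_1\oplus\mathfrak u$ be the corresponding Levi decomposition, and let $w_1$ be the restriction of $w$ to $\frg_1$. Then $\iota_g$ extends to an $A_{w_1}$-linear map $N_{w_1}\to M_w$, and the images of generators of $N_{w_1}$ generate $M_g$. They are killed by the $b_X$ with $X\in\mathfrak u\cap\Lambda_w$. They also satisfy Lem. \ref{lem-sub} (b) for every $f\in A_{w_1}$ which is subdominant on $N_{w_1}$. Thus $\Ch(M_g)$ lies in the union of the sets $V(\fra_w(\frb_1\oplus\mathfrak u))$, where $\frb_1$ runs through the minimal parabolic subalgebras of $\frg_1$. This union is contained in $\cN_{x,m}$.
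\end{proof}

\begin{cor}\label{cor-OS}
Let $\pi$ be a finitely generated admissible smooth representation of $G_1$. Let $W$ be a finite dimensional locally analytic representation of $P$ on which the unipotent radical acts unipotently. Then every subquotient of $\Ind_P^G(W\otimes\pi)$ has finite depth. This includes all principal series and all the representations $\mathcal F_P^G(\cdot,\pi)$ of \cite{OS}.
\end{cor}

\begin{proof}
By (\ref{eq-serre}) we may filter $W$ and assume that it is a representation of $G_1$. The Schneider-Stuhler resolution of $\pi$ (\cite[II.3.1]{SS}, and \cite{Vi} for general coefficients) is built from finite dimensional representations of stabilizers of facets. Tensor it with $W$ and dualize. By Cor. \ref{cor-equiv} (d), $W\otimes\pi$ has finite depth. Now apply Prop. \ref{prop-ind} and (\ref{eq-serre}). The locally $L$-analytic induction is a closed subrepresentation of the locally $\Qp$-analytic one, and the representations of \cite{OS} are closed subrepresentations of such inductions.
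\end{proof}

\begin{para}
Let $\mathcal F$ be a vector bundle on a Drinfeld space $\Omega$, with a continuous equivariant structure. The \v Cech complex of a $G$-stable affinoid covering, as used in \cite{LSW}, is a resolution of $\mathcal F(\Omega)$ of type (d). Hence $\mathcal F(\Omega)$ has finite depth whenever it is coadmissible.
\end{para}

\subsection{Unitary representations of $\GL_2(\Qp)$}

\begin{para}\label{colmez}
Let $G=\GL_2(\Qp)$, and let $K/\Qp$ be finite with residue field $\bbF$. Let $x_0$ be the standard vertex of the tree. Let $\pi$ be an admissible smooth $\bbF$-representation of finite length with a central character. By \cite[\S III.3, \S IV.2]{Co}, it has a finite dimensional subspace $W$, stable under the stabilizer of $x_0$, with the following two properties. Here $W_{gx_0}=gW$.
\begin{itemize}
\item[(a)] The sequence $\bigoplus_{\{y,z\}}W_y\cap W_z\to\bigoplus_yW_y\to\pi\to0$, indexed by the edges and the vertices, is exact.
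\item[(b)] The space $\pi^+=\sum_{j\geq0}\left(\begin{smallmatrix}p^j&\Zp\\0&1\end{smallmatrix}\right)W$ has finite dimensional invariants under every open subgroup of $\left(\begin{smallmatrix}1&\Zp\\0&1\end{smallmatrix}\right)$.
\end{itemize}
\end{para}

\begin{thm}\label{thm-GL2}
Let $\Pi$ be an admissible unitary Banach representation of $\GL_2(\Qp)$ with a central character, whose reduction $\pi$ has finite length. Then $\Pi^{an}$ has finite depth.
\end{thm}

The hypotheses hold for every absolutely irreducible admissible unitary $\Pi$ \cite{CDP}.

\begin{proof}
{\it Step 1.} Let $c$ be a large integer, $\Lambda=p^{c+4}\mathfrak{gl}_2(\Zp)$ and $H=\exp\Lambda$. For each vertex $y$ at distance $c$ from $x_0$, let $\pi_y$ be the sum of the $W_z$ over the subtree which starts at $y$ and points away from $x_0$. It is $H$-stable. By \ref{colmez} (a), the map $\bigoplus_y\pi_y\to\pi$ has finite dimensional kernel and cokernel. So the dual map
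$$\pi^\vee\lra N:=\bigoplus_y\pi_y^\vee$$
has kernel and cokernel killed by a power $\frm^q$ of the maximal ideal of $\bbF[[H]]$.

We claim that for each $y$ there are a Borel subalgebra $\frb_y$ and a vector $Z_y\in\Lambda\setminus p\Lambda$ such that
\begin{equation}\label{eq-GL2}
b_X\,\pi_y^\vee\subseteq b_{Z_y}^{p^2}\,\pi_y^\vee\qquad(X\in\frb_y\cap\Lambda).
\end{equation}
After conjugating by $\GL_2(\Zp)$ we have $\pi_y=g\pi^+$ with $g={\rm diag}(p^c,1)$. Take for $\frb_y$ the lower triangular matrices, and $Z_y=p^{c+4}E_{12}$. The invariants of $\exp(p^2Z_y)$ in $\pi_y$ are $gW'$, where $W'$ is the space of invariants of $\exp(p^6E_{12})$ in $\pi^+$. The space $W'$ is finite dimensional and does not depend on $c$. Since $g^{-1}Xg\in\Lambda$, the element $\exp X$ fixes $gW'$ if $c$ is large. Dualizing gives (\ref{eq-GL2}). We now fix such a $c$. Let $l$ be the number of vertices $y$.

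{\it Step 2.} By equivariance we need only consider $w=w_{x,m}$ with $\delta(x,x_0)\leq1/2$. For large $m$ the pair $(\Lambda,w)$ is adapted, with $\overline w\leq-1$ and $\overline w-\underline w\leq1$. Put $s=\rho(\underline w)$. Then $s^p\leq\|b_X\|\leq s$ for $X\in\Lambda\setminus p\Lambda$, and $\gamma\leq s$. Let $I^u\subseteq\bbF[[H]]$ be the image of the elements of $o_K[[H]]$ of norm at most $s^u$. We have
$$I^uI^{u'}\subseteq I^{u+u'},\qquad[I^u,I^{u'}]\subseteq I^{u+u'+1},\qquad I^u\subseteq I^{u-qp}\frm^q\quad(u\geq qp).$$

Choose any $X_y\in\frb_y\cap(\Lambda\setminus p\Lambda)$, and put $f=\prod_yb_{X_y}$. Write $\|f\|=s^a$, so that $a\leq pl$. To compute the action of $f$ on $\pi_y^\vee$, move the factor $b_{X_y}$ to the right and use (\ref{eq-GL2}). Since $p^2\geq p+1$, this gives $fN\subseteq I^{a+1}N$. By induction $f^kN\subseteq I^{k(a+1)}N$. Take $k=qp+1$. As $\frm^q$ kills the cokernel in Step 1, the space $f^k\pi^\vee$ lies in the sum of $I^{ka+1}\pi^\vee$ and the kernel. As $f^q$ kills the kernel, we obtain
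$$f^{k+q}\pi^\vee\subseteq I^{(k+q)a+1}\pi^\vee.$$

{\it Step 3.} Let $\xi$ be a column of generators, over $o_K[[H]]$, of the dual of the unit ball of $\Pi$. It generates the dual $M$ of $\Pi^{an}$ over $D(H)$ \cite[Thm. 7.1]{ST}. By Step 2,
$$f^{k+q}\xi=(E+\varpi E')\xi$$
with matrices over $o_K[[H]]$ and $\|E\|<\|f\|^{k+q}$. For large $m$ we have $|\varpi|<s^{(k+q)pl}\leq\|f\|^{k+q}$, uniformly in $x$ and in the $X_y$. So $f$ is subdominant on $M_w$.

If $p^jX_y$ is the $w$-primitive multiple of $X_y$, then $\sigma(b_{p^jX_y})=\sigma(b_{X_y})^{p^j}$ in $\gr A(\Lambda,w)$. Hence the product of the elements $b_{p^jX_y}$ is subdominant too. By Lem. \ref{lem-sub} (a), this property is the same over $A(\Lambda,w)$ and over $A_w$. Thus $\prod_y\fra_w(\frb_y)$ vanishes on $\Ch_w(M)$, and $\Ch_w(M)\subseteq\cN_{x,m}$.
\end{proof}

\subsection{Representations without a resolution}

Let $\bG$ be semisimple and nontrivial. Choose a torsion-free discrete cocompact subgroup $\Gamma\subset G$ \cite{BH}. The representation $V_\Gamma=C^{an}(\Gamma\backslash G,K)$ is admissible. Its dual $M_\Gamma$ is free of finite positive rank over $D(U)$ for each compact open subgroup $U$.

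\begin{prop}\label{prop-counter}
For every level $(e,r)$ there is an admissible representation with trivial infinitesimal character in which the $V_F$ span a dense subspace, but which has infinite depth. Its analytic Schneider-Stuhler complex is not a resolution at any level.
\end{prop}

\begin{proof}
Let $z_1,\dots,z_\ell$ generate the augmentation ideal of the center of $U(\frg)$, where $\ell$ is the absolute rank of $\frg$. They are central in $D(G)$, and $\ell<\dim\frb$. Put $M^1=M_\Gamma/\sum z_iM_\Gamma$. Let $M$ be the quotient of $M^1$ by the closed submodule $M''=\bigcap_F\ker(M^1\to M^1_F)$. The module $M''_F$ embeds in $M^1_F$ and is generated by $M''$, so it vanishes. Hence $M_F=M^1_F$ and $M$ embeds in $\prod_FM_F$. This gives the density.

At a vertex $x$, the stalk of $\tiM$ is a nonzero finite free module over $\overline D=D_r/(z_1,\dots,z_\ell)$, and $\overline D\neq0$ because it surjects onto $K$. Suppose that $M$ has finite depth. By Cor. \ref{cor-dim}, $\Ext^i_{D_r}(\overline D,D_r)=0$ for $i\leq\ell$. By dimension shifting the same vanishing holds for every finitely generated $\overline D$-module. In particular it holds for the homology modules of the Koszul complex of $z_1,\dots,z_\ell$ over $D_r$. Then the dual Koszul complex has no cohomology in degrees $\leq\ell$. But its cohomology in degree $\ell$ is $\overline D$, a contradiction. The last assertion follows from Cor. \ref{cor-equiv}.
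\end{proof}

\begin{prop}\label{prop-AS}
Let $G={\rm PGL}_2(\Qp)$, and let $(e,r)$ be a level with $e$ an integer. There is a locally analytic representation, in the category of solid representations used in \cite{AS}, whose analytic Schneider-Stuhler complex has surjective augmentation but is not exact.
\end{prop}

\begin{proof}
Put $V=V_\Gamma$, and let $F$ be an edge with vertices $x,y$. The lattice $\frg_{F,e+}$ has a basis $X_1,X_2,X_3$ such that $pX_1,X_2,X_3$ is a basis of $\frg_{x,e+}$ and $X_1,pX_2,X_3$ is a basis of $\frg_{y,e+}$. It is adapted to $\lambda_x$, $\lambda_y$ and $\lambda_F$. The monomial $b_1^kb_2^k$ has norm $(rr')^k$ for the first two valuations and norm $r^{2k}$ for the third, where $r'=\rho(t-1)>r$.

Choose $c_k\in K$ with $|c_k|(rr')^{-k}$ bounded above and below by positive constants. On one free summand $D(U_F^{(e)})$ of $M_\Gamma$, consider the linear form which sends $b_1^kb_2^k$ to $c_k$ and the other monomials to $0$. Extend it by zero to the other summands. By \ref{Mw} it is a vector $v\in V_x\cap V_y$ which is not in $V_F$.

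The $0$-chain with values $v$ at $x$ and $-v$ at $y$ is killed by the augmentation. A finite $1$-chain on the tree with this boundary would be supported on $F$, as one sees by inspecting its extremal edges. This would force $v\in V_F$. So the complex is not exact in degree $0$. Now replace $V$ by the image of the augmentation. This subrepresentation has the same spaces $V_F$, hence the same complex, and its augmentation is surjective.
\end{proof}

\begin{thebibliography}{DDMS}

\bibitem[AS]{AS} S. Agrawal, M. Strauch, {\it Resolutions for locally analytic representations}, arXiv:2409.05079.

\bibitem[Ar]{Ar} K. Ardakov, {\it Equivariant $\mathcal D$-modules on rigid analytic spaces}, Ast\'erisque 423 (2021).

\bibitem[AW]{AW} K. Ardakov, S. Wadsley, {\it $\widehat{\mathcal D}$-modules on rigid analytic spaces I}, J. reine angew. Math. 747 (2019).

\bibitem[BS]{BS} M. Bestvina, G. Savin, {\it Bounded contractions for affine buildings}, Proc. Amer. Math. Soc. 148 (2020).

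\bibitem[BKV]{BKV} R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, {\it On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016).

\bibitem[BH]{BH} A. Borel, G. Harder, {\it Existence of discrete cocompact subgroups of reductive groups over local fields}, J. reine angew. Math. 298 (1978).

\bibitem[Co]{Co} P. Colmez, {\it Repr\'esentations de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).

\bibitem[CD]{CD} P. Colmez, G. Dospinescu, {\it Compl\'et\'es universels de repr\'esentations de $\GL_2(\Qp)$}, Algebra Number Theory 8 (2014).

\bibitem[CDP]{CDP} P. Colmez, G. Dospinescu, V. Pa\v sk\=unas, {\it The $p$-adic local Langlands correspondence for $\GL_2(\Qp)$}, Camb. J. Math. 2 (2014).

\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, {\it Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[Em]{Em} M. Emerton, {\it Jacquet modules of locally analytic representations of $p$-adic reductive groups II}, preprint.

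\bibitem[GI]{GI} O. Goldman, N. Iwahori, {\it The space of $\mathfrak p$-adic norms}, Acta Math. 109 (1963).

\bibitem[Ho]{Ho} A. Hoffman, {\it On approximate solutions of systems of linear inequalities}, J. Res. Nat. Bur. Standards 49 (1952).

\bibitem[HPSS]{HPSS} C. Huyghe, D. Patel, T. Schmidt, M. Strauch, {\it $\mathscr D^\dagger$-affinity of formal models of flag varieties}, Math. Res. Lett. 26 (2019).

\bibitem[KP]{KP} T. Kaletha, G. Prasad, {\it Bruhat-Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[Ke]{Ke} K. Kedlaya, {\it Noetherian properties of Fargues-Fontaine curves}, Int. Math. Res. Not. (2016).

\bibitem[KS]{KS} J. Kohlhaase, B. Schraen, {\it Homological vanishing theorems for locally analytic representations}, Math. Ann. 353 (2012).

\bibitem[La]{La} A. Lahiri, {\it Resolutions of locally analytic principal series representations of $GL_2$}, arXiv:2008.04503.

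\bibitem[LSW]{LSW} Z. Li, B. Su, Z. Wu, {\it Bernstein-Zelevinsky duality for equivariant vector bundles on Drinfeld spaces}, arXiv:2611.23831.

\bibitem[MS]{MS} R. Meyer, M. Solleveld, {\it Resolutions for representations of reductive $p$-adic groups via their buildings}, J. reine angew. Math. 647 (2010).

\bibitem[MP]{MP} A. Moy, G. Prasad, {\it Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).

\bibitem[OS]{OS} S. Orlik, M. Strauch, {\it On Jordan-H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).

\bibitem[PSS]{PSS} D. Patel, T. Schmidt, M. Strauch, {\it Locally analytic representations and sheaves on the Bruhat-Tits building}, Algebra Number Theory 8 (2014); arXiv:1201.3646.

\bibitem[SS]{SS} P. Schneider, U. Stuhler, {\it Representation theory and sheaves on the Bruhat-Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[ST]{ST} P. Schneider, J. Teitelbaum, {\it Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

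\bibitem[SW]{SW} M. Strauch, Z. Wu, {\it Bernstein-Zelevinsky duality for locally analytic principal series representations}, arXiv:2501.04850.

\bibitem[Vi]{Vi} M.-F. Vign\'eras, {\it Cohomology of sheaves on the building and $R$-representations}, Invent. Math. 127 (1997).

\bibitem[Za]{Za} G. Z\'abr\'adi, {\it Generalized Robba rings}, with an appendix by P. Schneider, Israel J. Math. 191 (2012).

\end{thebibliography}

\end{document}
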